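\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}

\begin{document}

\title[]{On the triple correlation of the fractional parts of $\alpha n^\theta$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\RR^{(\nu)}_{\alpha,N}$ be the $\nu$-level correlation measure, at the scale of the mean spacing, of the numbers $\alpha n^\theta \pmod 1$, $\tau N<n\leq N$. We prove that for every non-integer $\theta>0$ the triple correlation is Poissonian on average over $\alpha$ in any compact interval $J\subset(0,\infty)$:
\begin{equation*}
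\frac{1}{|J|}\int_J \RR^{(3)}_{\alpha,N}(f)\,d\alpha\longrightarrow \int_{\R^2}f
\qquad \mbox{as $N\to\infty$.}
\end{equation*}
It follows that, for almost every $\alpha$, the gaps of $\alpha\sqrt n \pmod 1$ do not obey the law found by Elkies and McMullen for $\sqrt n$. We also show that for rational $\theta$ the averaged correlations of high level diverge.
\end{abstract}

\maketitle

\section{Introduction}

A sequence which is uniformly distributed modulo one may or may not look random at the scale of its mean spacing. The sequences $\alpha n^\theta$, with $\theta>0$ not an integer, are a standard test case. Elkies and McMullen \cite{EM} found that the gaps of $\sqrt n \pmod 1$ have a limiting distribution which is not exponential. The exponential law is expected when $\theta\neq\frac12$, and also when $\theta=\frac12$ and $\alpha^2$ is irrational (see \cite{EM}, \cite{RSh}).

Most of the evidence concerns the pair correlation. It is Poissonian for almost all $\alpha$, by \cite{AEM} when $\theta>1$ and by \cite{RT} when $\theta<1$. It is Poissonian for every $\alpha>0$ when $\theta$ is small (\cite{LST}, \cite{RSh}), the latest range being $\theta<\frac{77}{208}$ \cite{PC}. The pair correlation, however, does not detect the exceptional behavior of $\sqrt n$, for which it is also Poissonian once the squares are removed \cite{EMV}. For this one needs the triple correlation, about which much less is known. It is Poissonian for $\theta<\frac1{11}$ by \cite{LT}, and an improved range is announced in \cite{PC}. For $\alpha=1$ and almost all large $\theta$ it was determined in \cite{TY}. Here we determine its average over $\alpha$ for each non-integer $\theta$.

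Fix $0<\tau<1$, and let $M$ be the number of integers in $(\tau N,N]$. For $\nu\geq2$ and a compactly supported function $f$ on $\R^{\nu-1}$, set
\begin{equation*}
\RR^{(\nu)}_{\alpha,N}(f)=\frac1M
\sum_{\substack{\tau N<n_1,\dots,n_\nu\leq N\\ n_i\ \mathrm{distinct}}}\ \sum_{k\in\Z^{\nu-1}}
f\Big(\big(M(\alpha n_i^\theta-\alpha n_\nu^\theta-k_i)\big)_{1\leq i<\nu}\Big).
\end{equation*}
For independent uniform points the corresponding sum tends to $\int f$. Throughout, $J\subset(0,\infty)$ is a compact interval of positive length. Sections 2--5 contain the proof of the following result.

\begin{thm}\label{T1}
Let $\theta>0$ be any non-integer, and let $\nu\in\{2,3\}$. For every Riemann integrable function $f$ with compact support,
\begin{equation*}
\lim_{N\to\infty}\frac1{|J|}\int_J\RR^{(\nu)}_{\alpha,N}(f)\,d\alpha=\int_{\R^{\nu-1}}f .
\end{equation*}
\end{thm}

The case $\nu=2$ is easy and is included for later use. We do not prove convergence for individual values of $\alpha$, and the exponential law for the gaps remains open. Theorem \ref{T1} does show that this law is correct on average to first order at the origin. Let $G_{\alpha,N}(\lambda)$ be the proportion of the $N$ gaps between the points $\alpha n^\theta \pmod 1$, $1\leq n\leq N$, whose length is at most $\lambda/N$.

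\begin{cor}\label{C1}
Let $\theta>0$ be a non-integer and $\lambda>0$.

{\rm (i)} As $N\to\infty$, all limit points of $\frac1{|J|}\int_JG_{\alpha,N}(\lambda)\,d\alpha$ lie in $[\lambda-\frac{\lambda^2}2,\lambda]$.

{\rm (ii)} For almost every $\alpha>0$, $\ \limsup_N G_{\alpha,N}(\lambda)\geq\lambda-\frac{\lambda^2}2$.

{\rm (iii)} For almost every $\alpha>0$, the upper limit of $N$ times the longest gap is at least $2$.
\end{cor}

For $\sqrt n$ one has $G_{1,N}(\lambda)\to6\lambda/\pi^2$ when $\lambda\leq\frac12$ \cite{EM}, and this is less than $\lambda-\frac{\lambda^2}2$. Thus the Elkies--McMullen law fails for $\alpha\sqrt n$ for almost every $\alpha$.

Theorem \ref{T1} cannot be extended to all levels.

\begin{thm}\label{T2}
Let $\theta=p/s$ with $p,s$ positive integers, and let $\nu\geq2$. There is $c>0$ such that for every $\lambda>0$ and all large $N$
\begin{equation*}
\frac1{|J|}\int_J\RR^{(\nu)}_{\alpha,N}\big(\mathbf 1_{[-\lambda,\lambda]^{\nu-1}}\big)\,d\alpha\geq c\lambda N^{(\nu-2s-p)/s}.
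\end{equation*}
\end{thm}

On taking $\lambda$ small we see that the averaged correlation of level $2s+p$ is not Poissonian, and those of higher level diverge. For $\alpha\sqrt n$ this leaves only the level $4$ undecided.

For integer exponents, the pair correlation was found for almost all $\alpha$ in \cite{RS}. The triple correlation of $\alpha n^2$ was studied at coarser scales in \cite{TW}, and higher correlations of $\alpha n^d$ are treated in \cite{LRT}. The closest analogue of Theorem \ref{T1} is the result of Aistleitner, Blomer and Radziwi\l\l\ \cite{ABR} on the averaged triple correlation of the spectra of flat tori, from which they also deduce the existence of long gaps.

Averaging over $\alpha$ turns our problem into one about rational points near plane curves. When $\theta<1$, a theorem of Huxley \cite{Hux} is sufficient, after two applications of Poisson summation. When $\theta>1$ it just fails to be sufficient, and we begin by improving it for points which are very close to a curve other than a conic.

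We write $e(x)=e^{2\pi ix}$, and $\|x\|$ for the distance from $x$ to $\Z$. Implied constants may depend on $\theta$, $\tau$, $J$, the test functions and the small number $\eps>0$.

\section{Rational points very close to a curve}

For a function $F$ on a compact interval $\II$, let $\NN_F(Q,\Delta)$ be the number of distinct rational points $(a/q,b/q)$ with
\begin{equation*}
1\leq q\leq Q,\qquad a/q\in\II,\qquad |b/q-F(a/q)|\leq\Delta .
\end{equation*}
We use Huxley's theorem in the following form (see also \cite{VV}, \cite{Hua}).

\begin{lem}\label{Hux} {\rm (\cite{Hux})}
If $F$ is of class $C^2$ and $C^{-1}\leq|F''|\leq C$ on an interval $\II\subset[-C,C]$, then
\begin{equation*}
\NN_F(Q,\Delta)\ll_{C,\eps}Q^\eps(\Delta Q^3+Q).
\end{equation*}
\end{lem}

The parabola shows that the term $Q$ cannot be reduced in general. We call a family of functions $F_t$ on $\II$ \emph{admissible} if $t$ runs over a compact subset of a Euclidean space, $F_t(u)$ is real analytic in $(t,u)$, $F_t''$ has no zero on $\II$, and no $F_t$ has its graph contained in a conic.

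\begin{prop}\label{P1}
Given an admissible family and $0<\sigma\leq1$, there is $\eta>0$ such that, uniformly for $F$ in the family,
\begin{equation*}
\NN_F(Q,Q^{-2-\sigma})\ll Q^{1-\eta}.
\end{equation*}
\end{prop}

Five nearby points determine a conic of small discriminant. We show that this conic captures all the points for as long as it remains moderately close to the curve, while it is very close on only a small part of that stretch. This follows the pattern of the linearization method of Dani and Margulis \cite{DM}. The next lemma is a uniform version of \cite[Prop.~3.4]{KM}.

\begin{lem}\label{good}
For an admissible family there are $m\geq1$ and $\ell_0>0$ with the following property. If $G$ is a nonzero real ternary quadratic form, $p(u)=G(1,u,F(u))$, and $I\subset\II$ is an interval of length $\ell\leq\ell_0$, then
\begin{equation*}
\big|\{u\in I:\ |p(u)|\leq\delta\sup\nolimits_I|p|\}\big|\ll\delta^{1/m}\ell\qquad(0<\delta<1).
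\end{equation*}
\end{lem}

{\sl Proof.} We may assume that $G$ has norm one. The analytic function $p$ is not identically zero. By compactness there is $m$ such that $\max_{j\leq m}|p^{(j)}(u)|\gg1$ for all $F$, $G$ and $u$. Also $p^{(m+1)}\ll1$. If $\ell_0$ is small, Taylor's formula therefore gives
\begin{equation*}
\sup\nolimits_I|p|\asymp\max_{j\leq m}\ell^j|p^{(j)}(u)|\gg\ell^m\qquad\mbox{for every $u\in I$.}
\end{equation*}
Rescale $I$ to $[0,1]$ and $p$ to have supremum one. The new function is bounded in $C^{m+1}$, and $[0,1]$ splits into $O(1)$ intervals, on each of which one derivative of order at most $m$ is $\gg1$ in absolute value. The usual sublevel set estimate applies on each of them. \qed

\medskip

{\sl Proof of Proposition \ref{P1}.} We may assume that $|\II|\leq\ell_0$. By dyadic summation it suffices to count the points whose least common denominator $q$ lies in $(Q/2,Q]$, for large $Q$. We identify them with the primitive vectors $(q,a,b)$. Their abscissas are distinct, since two different ordinates differ by at least $Q^{-2}$. Put $K=Q^\kappa$, with $\kappa>0$ small in terms of $\sigma$ and $m$. The letter $C$ denotes absolute constants, not always the same.

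{\bf Step 1.} Order the points by abscissa. Suppose that two consecutive points $P,P'$ have abscissas at most $(KQ)^{-1}$ apart. The vectors $iP+jP'$, with $1\leq i,j\leq K$ coprime, give $\gg K^2$ rational points on the open chord between them. These have denominator at most $2KQ$ and lie within $O((KQ)^{-2})$ of the curve. Different chords are disjoint, so by Lemma \ref{Hux} there are $O(Q^{1+\eps}/K)$ such pairs. We discard the right member of each pair. The remaining abscissas are $(KQ)^{-1}$-separated.

Divide $\II$ into equal intervals of length between $K/Q$ and $2K/Q$. Each contains $O(K^2)$ of the remaining abscissas. Call it \emph{rich} if it contains at least five, and let $E$ be the union of the rich intervals. The total number of points is
\begin{equation}\label{2.1}
\ll Q^{1+\eps}/K+KQ\,|E| .
\end{equation}

{\bf Step 2.} For $u_0\in\II$ we introduce the coordinates
\begin{equation*}
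X_0=q/Q,\qquad X_1=a-u_0q,\qquad X_2=Q\big(b-F(u_0)q-F'(u_0)X_1\big).
\end{equation*}
This linear substitution has determinant one. Put $\beta=F''(u_0)/2$ and $v=Q(u-u_0)$. The vector $Q\cdot(1,u,F(u))$ becomes
\begin{equation}\label{2.2}
\big(1,\,v,\,\beta v^2+O(|v|^3/Q)\big),
\end{equation}
and one of our points, with abscissa $u$ and $|v|\leq2K$, becomes
\begin{equation}\label{2.3}
X_0\big(1,\,v,\,\beta v^2+O(K^3Q^{-\sigma})\big),\qquad \tfrac12<X_0\leq1 .
\end{equation}

Let $I$ be rich, take $u_0\in I$, and choose five of the remaining points $P_1,\dots,P_5$ over $I$. Their values of $v$ are $K^{-1}$-separated. By \eqref{2.3} and Vandermonde's formula, the integers $[ijk]=\det(P_i,P_j,P_k)$ are nonzero for distinct $i,j,k$. Hence the five points lie on a unique conic, with equation
\begin{equation*}
[135][245]\,[12X][34X]-[125][345]\,[13X][24X]=0 .
\end{equation*}
Let $G_I$ be the primitive integral form in $(q,a,b)$ obtained by dividing the left side by its content. In the coordinates $X_i$ its coefficients are $O(K^C)$. Consequently
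\begin{equation}\label{2.4}
\det G_I\ll K^C .
\end{equation}
In these coordinates the quartic polynomial $G_I(1,v,\beta v^2)$ is $O(K^CQ^{-\sigma})$ at five $K^{-1}$-separated values of $v$. By Lagrange interpolation a bound of the same form holds for all $|v|\leq2K$. Let $p_I(u)$ be the value of $G_I$ at the vector $Q\cdot(1,u,F(u))$. By \eqref{2.2},
\begin{equation}\label{2.5}
p_I(u)\ll K^CQ^{-\sigma}\qquad(u\in I).
\end{equation}

{\bf Step 3.} Let $I^*\supset I$ be the largest subinterval of $\II$ on which $|p_I|\leq K^{-5}$. Since $G_I$ is integral and nonzero, admissibility gives $\sup_\II|p_I|\gg Q^2$. Hence $I^*\neq\II$, and $\sup_{I^*}|p_I|=K^{-5}$.

We claim that $G_{I'}=\pm G_I$ for every rich interval $I'$ which meets $I^*$. Use the coordinates attached to a point $u_0\in I'\cap I^*$, and let $A$ be the largest absolute value of a coefficient of $G_I$ in these coordinates. The interval $I^*$ contains an interval of length $1/Q$ with endpoint $u_0$. By \eqref{2.2}, the coefficients of the quartic $G_I(1,v,\beta v^2)$ are therefore $O(K^{-5}+A/Q)$. The forms which vanish on $(1,v,\beta v^2)$ are the multiples of $X_0X_2-\beta X_1^2$. So for some real $\mu$ we have, coefficient by coefficient,
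\begin{equation*}
G_I=\mu\,(X_0X_2-\beta X_1^2)+O(K^{-5}+A/Q).
\end{equation*}
This gives $A\ll|\mu|+1$. If $|\mu|\geq1$, then $|\det G_I|\asymp|\mu|^3$. The determinant does not depend on $u_0$, so \eqref{2.4} yields $|\mu|+A\ll K^C$. By \eqref{2.3}, the value of $G_I$ at each point over $I'$ is
\begin{equation*}
\ll K^CQ^{-\sigma}+K^{-1}.
\end{equation*}
Being an integer, it is zero. The claim follows from the uniqueness of the conic through five points.

{\bf Step 4.} By the claim, \eqref{2.5} holds throughout $E\cap I^*$. Lemma \ref{good} then gives
\begin{equation*}
|E\cap I^*|\ll(K^CQ^{-\sigma})^{1/m}|I^*| .
\end{equation*}
The intervals $I^*$ cover $E$, and we may extract a subcover of multiplicity at most two. Thus $|E|\ll(K^CQ^{-\sigma})^{1/m}\ll K^{-2}$ if $\kappa$ is small enough. Now \eqref{2.1} proves the proposition with $\eta=\kappa/2$. \qed

\section{The average for $\theta>1$}

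The correlation measures are positive. To prove Theorem \ref{T1} it is therefore enough to show that
\begin{equation}\label{3.1}
\int\RR^{(\nu)}_{\alpha,N}(f)\rho(\alpha)\,d\alpha\longrightarrow\int f\int\rho
\end{equation}
for $f\in C_c^\infty(\R^{\nu-1})$ and $\rho\in C_c^\infty(0,\infty)$.

In this section $\theta>1$. We put $\sigma=\min\{1,\frac{\theta-1}3\}$ and take $\eps<\sigma$. For $\nu=3$, Poisson summation in $k$ transforms the left side of \eqref{3.1} into
\begin{equation*}
\frac1{M^3}\sum_{n}\ \sum_{\substack{c\in\Z^3\\c_1+c_2+c_3=0}}
\widehat f\Big(\frac{c_1}M,\frac{c_2}M\Big)\,\widehat\rho\big(-c_1n_1^\theta-c_2n_2^\theta-c_3n_3^\theta\big),
\end{equation*}
where $n$ runs over triples of distinct integers in $(\tau N,N]$. The terms with $c=0$ give $\int f\int\rho+O(N^{-1})$. The others give $O(N^{-3}T_N+N^{-1})$, where $T_N$ is the number of pairs $(n,c)$ with
\begin{equation}\label{3.2}
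c_1+c_2+c_3=0,\qquad0<\max|c_i|\leq N^{1+\eps},\qquad
|c_1n_1^\theta+c_2n_2^\theta+c_3n_3^\theta|\leq N^\eps .
\end{equation}
Since $|n_i^\theta-n_j^\theta|\gg N^{\theta-1}$ for $i\neq j$, no $c_i$ in \eqref{3.2} vanishes when $N$ is large. For the same reason the analogous system for $\nu=2$ has no solutions, which settles that case. The case $\nu=3$ follows from

\begin{prop}\label{P2}
If $\theta>1$ is not an integer and $\eps$ is small enough, then $T_N\ll N^{3-\eps}$.
\end{prop}

{\sl Proof.} We may assume that $|c_1|\leq|c_2|\leq|c_3|$, so that $t=-c_1/c_3\in(0,\frac12]$. On the domain $0\leq t\leq\frac12$, $u>0$, $tu^\theta<1$, define
\begin{equation*}
y_t(u)=\Big(\frac{1-tu^\theta}{1-t}\Big)^{1/\theta},\qquad
F_t(u)=\frac{y_t(u)-1}t,\qquad F_0(u)=\frac{1-u^\theta}\theta .
\end{equation*}
The function $F_t(u)$ is analytic in $(t,u)$, and
\begin{equation*}
F_t''(u)=-(\theta-1)(1-t)^{-2}u^{\theta-2}y_t(u)^{1-2\theta}\neq0 .
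\end{equation*}
Suppose that an arc of the graph of $F_t$ lies on a conic. The conic is nonsingular, and by analytic continuation it contains the whole graph. Since $F_t'(0)=0$, the function $F_t$ is then analytic at $u=0$. This is impossible, because $|F_t(u)-F_t(0)|\asymp u^\theta$ as $u\to0$ and $\theta\notin\Z$. Hence the functions $bF_t$, $1\leq b\leq2$, form an admissible family on any compact rectangle in the domain.

Divide the last inequality in \eqref{3.2} by $|c_3|n_3^\theta$. We find that $(t,n_1/n_3)$ lies in a fixed compact subset of the domain, which we cover by finitely many rectangles, and that
\begin{equation*}
n_2/n_3=y_t(n_1/n_3)+O\big(N^{\eps-\theta}/|c_3|\big).
\end{equation*}
Put $L=\lceil1/t\rceil$, so that $1\leq Lt\leq2$. The rational point
\begin{equation}\label{3.3}
\Big(\frac{n_1}{n_3},\ \frac{L(n_2-n_3)}{n_3}\Big)
\end{equation}
lies within $\Delta\ll N^{\eps-\theta}/|c_1|$ of the graph of $F=LtF_t$.

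Let $q=n_3/\gcd(n_1,n_2,n_3)$. There are $O(N^{3/2})$ triples $n$ with $q\leq N^{1/4}$. For each of them $c_1$ determines $c$, so they contribute $O(N^{5/2+\eps})$.

Now fix $c$ and a dyadic range $Q/2<q\leq Q$ with $N^{1/4}\leq Q\leq2N$. The point \eqref{3.3} has denominator at most $Q$ and determines $n$ up to a scalar factor. The number of triples $n$ is thus
\begin{equation*}
\ll\frac NQ\,\NN_F(Q,\Delta).
\end{equation*}
If $|c_1|\geq N^{1-\sigma}$, then $\Delta\leq Q^{-2-\sigma}$ for large $N$. By Proposition \ref{P1} these vectors $c$ contribute $O(N^{3-\eta/4+2\eps})$ in all. By Lemma \ref{Hux} the other vectors contribute
\begin{equation*}
\ll N^\eps\sum_{0<|c_1|<N^{1-\sigma}}\ \sum_{|c_2|\leq N^{1+\eps}}\Big(\frac{N^{3+\eps-\theta}}{|c_1|}+N\Big)
\ll N^{4-\theta+4\eps}+N^{3-\sigma+2\eps}.
\end{equation*}
All these bounds are $O(N^{3-\eps})$ when $\eps$ is small. \qed

\section{A formula for the average when $\theta<1$}

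Let $0<\theta<1$, and put
\begin{equation*}
s=1/\theta>1,\qquad R=N^\theta,\qquad\gamma=\alpha^{-s}.
\end{equation*}
For $h,n\in\Z^\nu$ and $\xi\in[0,1]$ with all $h_i+\xi>0$, we write
\begin{equation*}
x_i=\frac{h_i+\xi}R,\qquad y_i=R\big(n_i-\gamma(h_i+\xi)^s\big).
\end{equation*}
For $W\in C_c^\infty\big((0,\infty)\times(0,\infty)^\nu\times\R^\nu\big)$ consider
\begin{equation*}
S_N(W)=\int_0^\infty\!\!\int_0^1\sum_{\substack{h\in\Z^\nu\\h_i\ \mathrm{distinct}}}\ \sum_{n\in\Z^\nu}W(\gamma,x,y)\,d\xi\,d\gamma .
\end{equation*}

\begin{prop}\label{P3}
For $\nu\in\{2,3\}$ and every $\eps>0$,
\begin{equation*}
S_N(W)=\int W+O\big(N^{-\theta}+N^{-\frac{1-\theta}2+\eps}\big).
\end{equation*}
\end{prop}

Let us deduce \eqref{3.1} from this. Choose $\psi\in C_c^\infty(\R)$ with integral one, and put $z_i=M(\alpha n_i^\theta-h_i-\xi)$. Summing over $h_\nu$ and integrating over $\xi$, with the differences $h_i-h_\nu$ fixed, shows that
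\begin{equation*}
\RR^{(\nu)}_{\alpha,N}(f)=\int_0^1\sum_{h\in\Z^\nu}\ \sum_{\substack{\tau N<n_i\leq N\\n_i\ \mathrm{distinct}}}
f(z_1-z_\nu,\dots,z_{\nu-1}-z_\nu)\,\psi(z_\nu)\,d\xi .
\end{equation*}
In the nonzero terms the $z_i$ are bounded. So for large $N$ the $n_i$ are distinct if and only if the $h_i$ are. From $n_i=\gamma(h_i+\xi+z_i/M)^s$ we get, uniformly,
\begin{equation*}
z_i=\frac{(1-\tau)y_i}{s\gamma x_i^{s-1}}+o(1),\qquad\frac{n_i}N=\gamma x_i^s+o(1).
\end{equation*}
By Proposition \ref{P3} the positive measures $S_N$ converge vaguely to Lebesgue measure. We may therefore apply them to bounded, compactly supported functions which are continuous almost everywhere. Changing variables from $y$ to $z$ in the limit, and noting that
\begin{equation*}
\int_{\tau<\gamma x^s\leq1}\frac{s\gamma x^{s-1}}{1-\tau}\,dx=1,
\end{equation*}
we obtain \eqref{3.1}.

We now expand $S_N(W)$. Put $k_i=h_i-h_\nu$ and $x=x_\nu$, so that $x_i=x+k_i/R$. Poisson summation in $n$ gives
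\begin{equation}\label{4.1}
S_N(W)=R^{1-\nu}\sum_k\sum_{r\in\Z^\nu}I(k,r).
\end{equation}
Here $k_1,\dots,k_{\nu-1}$ and $k_\nu=0$ are distinct integers of size $O(R)$,
\begin{equation*}
I(k,r)=\iint\widehat W\Big(\gamma,(x_i),\frac rR\Big)e\big(-\gamma N\Phi(x)\big)\,dx\,d\gamma,
\qquad\Phi(x)=\sum_{i=1}^\nu r_ix_i^s,
\end{equation*}
and $\widehat W$ is the Fourier transform in $y$. The terms with $r=0$ form a Riemann sum, equal to $\int W+O(1/R)$. Those with $\max|r_i|>P:=RN^\eps$ are \emph{negligible}, by which we mean $O(N^{-A})$ for every $A$.

\section{Estimating the sum $S_N(W)$}

In this section we prove Proposition \ref{P3}. Assume that $2\eps<1-\theta$. For each $k$ we let $x$ range over an interval on which all $x_i\asymp1$, and which contains the support of the integrand with a fixed margin.

Let first $\nu=3$, and put $g(x)=x^s$. Newton's interpolation formula gives, in terms of divided differences,
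\begin{equation*}
\Phi(x)=q\,g[x_1]+u\,g[x_1,x_2]+w\,g[x_1,x_2,x_3],
\end{equation*}
where
\begin{equation*}
q=\sum r_i,\qquad u=\frac1R\sum r_i(k_i-k_1),\qquad w=\frac{r_3(k_3-k_1)(k_3-k_2)}{R^2}.
\end{equation*}
As functions of $x$, the three divided differences have bounded derivatives of all orders, and their Wronskian is $\pm s^2(s-1)(x_1x_2x_3)^{s-2}$. With $D=|q|+|u|+|w|$ we therefore have, uniformly in $k$ and $x$,
\begin{equation}\label{5.1}
|\Phi|+|\Phi'|+|\Phi''|\asymp D,\qquad\Phi^{(j)}\ll_jD .
\end{equation}

For $\nu=2$ there is no term $w$, the Wronskian is $\pm s(x_1x_2)^{s-1}$, and so $|\Phi|+|\Phi'|\asymp D$. Here $D\geq1/R$ whenever $r\neq0$. By Lemma \ref{A1} of the Appendix all these terms are negligible, which proves the proposition for $\nu=2$. We return to $\nu=3$ and $r\neq0$.

{\bf Case 1.} $D<N^{2\eps-1}$.

Since $q$ and $Ru$ are integers, both vanish. Then $r_3\neq0$, and $r$ is determined by $r_3$ and $k$. The nonzero integer $r_3k_1k_2=R^2w$ has absolute value at most $R^2N^{2\eps-1}$. By the divisor bound there are $O(R^2N^{3\eps-1})$ such pairs $(k,r)$. They contribute $O(N^{3\eps-1})$ to \eqref{4.1}.

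{\bf Case 2.} $D\geq N^{2\eps-1}$.

Put $\delta=N^{\eps-1}$. By \eqref{5.1} and Lemma \ref{A1}, $I(k,r)\ll(ND)^{-1/2}$, and $I(k,r)$ is negligible unless there is an $x$ with
\begin{equation}\label{5.2}
\Phi'(x)=0,\qquad|\Phi(x)|\leq\delta .
\end{equation}
Assume that such an $x$ exists. The differences
\begin{equation*}
d_1=x_2-x_3,\qquad d_2=x_3-x_1,\qquad d_3=x_1-x_2
\end{equation*}
depend only on $k$. Let $a$ and $b$ be the least and the greatest of the $|d_i|$. Permuting the indices, which does not affect $\Phi$ or $q$, we may suppose that $a=|d_1|$. Then $|d_2|,|d_3|\geq b/2$.

Put $c_i=r_ix_i^{s-1}$ and $\Lambda=c_1/d_1$. Conditions \eqref{5.2} say that $\sum c_i=0$ and $|\sum c_ix_i|\leq\delta$. Since $\sum d_i=\sum d_ix_i=0$, it follows that
\begin{equation}\label{5.3}
(c_1,c_2,c_3)=\Lambda(d_1,d_2,d_3)+(0,\omega,-\omega),\qquad|\omega|\leq\delta/a .
\end{equation}
For any function $\varphi$ one has $\sum d_i\varphi(x_i)=-d_1d_2d_3\,\varphi[x_1,x_2,x_3]$. Also $|\Lambda d_1d_2d_3|\asymp|r_1|b^2$. Taking $\varphi(x)=1/x$, we see that
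\begin{equation*}
\Phi''(x)=s(s-1)\sum\frac{c_i}{x_i}=-s(s-1)\frac{\Lambda d_1d_2d_3}{x_1x_2x_3}+O(\delta).
\end{equation*}
As $D\geq N^\eps\delta$, relations \eqref{5.1} and \eqref{5.2} now give $D\asymp|r_1|b^2$. In particular $r_1\neq0$, and
\begin{equation}\label{5.4}
I(k,r)\ll N^{-1/2}|r_1|^{-1/2}b^{-1}.
\end{equation}
Moreover $|\Lambda d_3|\asymp|r_1|b/a\gg N^\eps\delta/a$. Hence $|r_3|\asymp|r_1|b/a$ by \eqref{5.3}, and
\begin{equation}\label{5.5}
|r_1|\ll Pa/b .
\end{equation}

Next we show that $r$ lies near a curve whose curvature is controlled uniformly in $k$. Put
\begin{equation*}
L=\lceil b/a\rceil,\qquad e_1=\frac{x_1-x_3}b,\qquad e_2=\frac{x_2-x_3}b,\qquad z=\frac b{x_3}.
\end{equation*}
Then $|e_1|\asymp|e_1-e_2|\asymp L|e_2|\asymp1$ and $x_i=x_3(1+ze_i)$ for $i=1,2$. From \eqref{5.3}, and from $x_2^{1-s}-x_3^{1-s}\ll a$, we get
\begin{equation}\label{5.6}
\frac{r_3}{Lr_1}=U(z)+O\Big(\frac\delta{b|r_1|}\Big),\qquad
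\frac{r_2+r_3}{r_1}=V(z)+O\Big(\frac\delta{|r_1|}\Big),
\end{equation}
where
\begin{equation*}
\begin{split}
U(z)&=\frac{e_1-e_2}{Le_2}\,(1+ze_1)^{s-1},\\
V(z)&=(1+ze_1)^{s-1}\Big(-1+(s-1)e_1\int_0^z(1+te_2)^{-s}dt\Big).
\end{split}
\end{equation*}
We consider these functions on the interval defined by $|z|\leq C$ and $1+ze_i\geq C^{-1}$ for $i=1,2$. If $C$ is a large constant, it contains the relevant values of $z$ with a fixed margin. On this interval $U$ and $V$ have bounded derivatives of all orders, $|U'|\asymp1$, and
\begin{equation*}
\frac d{dz}\,\frac{V'(z)}{U'(z)}=sLe_2\,(1+ze_2)^{-s-1}.
\end{equation*}
Thus $V=F\circ U$, where $F$ depends only on $k$, has bounded derivatives, and satisfies $|F''|\asymp1$. By \eqref{5.6},
\begin{equation*}
r_2+r_3=r_1F\Big(\frac{r_3}{Lr_1}\Big)+O\Big(\frac\delta b\Big).
\end{equation*}
Since $\delta/b\leq\delta R=o(1)$, the pair $(r_1,r_3)$ determines $r_2$. By Lemma \ref{A2}, for given $k$ the number of these vectors $r$ with $X\leq|r_1|<2X$ is
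\begin{equation*}
\ll N^\eps\,\frac ba\Big(X+\frac{\delta X^2}b\Big).
\end{equation*}
We multiply by \eqref{5.4} and sum over the dyadic $X$ allowed by \eqref{5.5}. The contribution of Case 2 to \eqref{4.1} is then
\begin{equation}\label{5.7}
\ll\frac{N^\eps P^{1/2}}{R^2N^{1/2}}\sum_k\Big(\frac1{\sqrt{ab}}+\frac{\delta P}{b^2}\Big).
\end{equation}
Here $Ra$ and $Rb$ are integers with $1\leq Ra\leq Rb\ll R$, and each such pair comes from $O(1)$ vectors $k$. Hence
\begin{equation*}
\sum_k\frac1{\sqrt{ab}}\ll R^2,\qquad\sum_k\frac1{b^2}\ll R^2\log R .
\end{equation*}
Since $\delta P\leq1$, the expression \eqref{5.7} is $O\big(N^{2\eps}(R/N)^{1/2}\big)$. This completes the proof of Proposition \ref{P3}, and with it the proof of Theorem \ref{T1}. \qed

\section{On the gaps and the higher level correlations}

{\sl Proof of Corollary \ref{C1}.} We first work with the $M$ points $\alpha n^\theta\pmod1$, $\tau N<n\leq N$. They are distinct for all but countably many $\alpha$.

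(i) For each point $x$, let $Y$ be the number of points in $(x,x+\lambda/M]$. The gap following $x$ is at most $\lambda/M$ exactly when $Y\geq1$, and
\begin{equation*}
Y-\tfrac12Y(Y-1)\leq\mathbf 1_{Y\geq1}\leq Y .
\end{equation*}
By Theorem \ref{T1}, the averages of $Y$ and $Y(Y-1)$ over $x$ and $\alpha\in J$ tend to $\lambda$ and $\lambda^2$. Restoring the points with $n\leq\tau N$ changes the number of gaps below any given length by $O(\tau N)$. Since $M/N\to1-\tau$, the assertion follows on letting $\tau\to0$.

(ii) By (i) and Fatou's lemma, the average of $\limsup_NG_{\alpha,N}(\lambda)$ over every $J$ is at least $\lambda-\frac{\lambda^2}2$. Now apply Lebesgue's differentiation theorem.

(iii) Let $0<\lambda<2$. Let $Z$ be the number of the $M$ points in $[\xi,\xi+\lambda/M]$, with $(\alpha,\xi)$ uniformly distributed in $J\times\R/\Z$. By Theorem \ref{T1} the first three factorial moments of $Z$ tend to $\lambda$, $\lambda^2$ and $\lambda^3$. The mean of $(Z-1)(Z-3)(Z-4)$ therefore tends to
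\begin{equation*}
\lambda^3-5\lambda^2+12\lambda-12=(\lambda-2)(\lambda^2-3\lambda+6)<0 .
\end{equation*}
This polynomial in $Z$ is nonnegative at the positive integers and equals $-12$ at zero. So for large $N$ the probability that $Z=0$ is at least some $c(\lambda)>0$, which is independent of $J$ and $\tau$. The points with $n\leq\tau N$ meet the interval with probability $O(\tau)$ as $\tau\to0$. Taking $\tau$ small, we find that for all large $N$ the set of $\alpha\in J$ with a gap of length at least $\lambda/N$ has measure at least $\frac12c(\lambda)|J|$. The same bound holds for the set of $\alpha\in J$ for which this happens infinitely often. As $J$ is arbitrary, Lebesgue's density theorem shows that it happens infinitely often for almost every $\alpha$. Finally let $\lambda\to2$. \qed

\medskip

As in \cite{RSZ} and \cite{BZ}, the divergence of the higher correlations is obtained by exhibiting a large cluster.

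\medskip

{\sl Proof of Theorem \ref{T2}.} Fix a fraction $a/q$ in the interior of $J$. There are $K\asymp N^{1/s}$ integers $n=(qm)^s$ in $(\tau N,N]$, and $\frac aqn^\theta$ is an integer for each of them. If
\begin{equation*}
0\leq\alpha-\frac aq\leq\frac\lambda{MN^\theta},
\end{equation*}
then all the corresponding points $\alpha n^\theta$ lie in $[0,\lambda/M]$ modulo one. For large $N$ these values of $\alpha$ belong to $J$. Their contribution to the integral is at least
\begin{equation*}
\frac\lambda{MN^\theta}\cdot\frac{K(K-1)\cdots(K-\nu+1)}M\gg\lambda N^{\nu/s-2-\theta},
\end{equation*}
with a constant independent of $\lambda$. \qed

\section{Appendix}

Here $\II$ is an interval of length $\asymp1$ with bounded endpoints, and $\II'\subset\II$ is an interval at distance $\gg1$ from those endpoints. The estimates depend only on the constants implied in the hypotheses.

\begin{lem}\label{A1}
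Let $A(\gamma,x)$ have bounded derivatives of all orders, and be supported where $\gamma\asymp1$ and $x\in\II'$. Let $B\geq1$, and suppose that the real function $\Psi$ satisfies
\begin{equation*}
|\Psi|+|\Psi'|+|\Psi''|\gg B,\qquad\Psi^{(j)}\ll_jB\quad(j\geq0)
\end{equation*}
on $\II$. Then $\iint A(\gamma,x)e(\gamma\Psi(x))\,dx\,d\gamma\ll B^{-1/2}$. If $0<Z\leq B$ and $|\Psi|>Z$ at every critical point of $\Psi$ in $\II$, then the integral is $O_j(Z^{-j})$ for every $j$.
\end{lem}

{\sl Proof.} By a partition of unity we may assume that $x$ is confined to an interval of small fixed length, and that one of $|\Psi|$, $|\Psi'|$, $|\Psi''|$ is $\gg B$ on the concentric interval three times as long. In the first two cases, integration by parts in $\gamma$ or in $x$ gives $O(B^{-j})$. The same holds in the third case if the longer interval contains no critical point, since then $|\Psi'|\gg B$ on the shorter one.

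Otherwise let $x_0$ be the critical point, and change variables so that $\Psi(x)=\Psi(x_0)\pm Bv^2$. After replacing $v$ by $v/\sqrt\gamma$, the integral becomes
\begin{equation*}
\int e\big(\gamma\Psi(x_0)\big)\Big(\int\widetilde A(\gamma,v)e(\pm Bv^2)\,dv\Big)d\gamma,
\end{equation*}
where $\widetilde A$ has bounded support and bounded derivatives. The inner integral and its derivatives in $\gamma$ are $O(B^{-1/2})$. Integration by parts in $\gamma$ gives the bound $O\big(B^{-1/2}(1+|\Psi(x_0)|)^{-j}\big)$. \qed

\medskip

The next lemma is deduced from Lemma \ref{Hux} by passing to the dual curve, as in Vaughan and Velani \cite{VV}. What matters for us is the linear dependence on $L$.

\begin{lem}\label{A2}
Suppose that $F$ and all its derivatives are bounded on $\II$, and that $|F''|\asymp1$. For every integer $L\geq1$, every $X\geq1$ and every $\zeta>0$,
\begin{equation*}
\#\Big\{(m,l)\in\Z^2:\ X\leq m<2X,\ \frac l{Lm}\in\II',\ \Big\|mF\Big(\frac l{Lm}\Big)\Big\|\leq\zeta\Big\}
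\ll LX^\eps(X+\zeta X^2).
\end{equation*}
\end{lem}

{\sl Proof.} We may assume that $\zeta\leq\frac14$. Let $H$ be the integer part of $\min\{X,\frac1{4\zeta}\}$. Choose a smooth majorant $A\geq0$ of the indicator function of $[1,2]\times\II'$, with slightly larger support. By means of the Fej\'er kernel, the number in question is
\begin{equation*}
\ll\frac1H\sum_{|h|<H}\Big|\sum_{m,l}A\Big(\frac mX,\frac l{Lm}\Big)e\Big(hmF\Big(\frac l{Lm}\Big)\Big)\Big| .
\end{equation*}
Poisson summation in $l$ and $m$ bounds this by
\begin{equation}\label{A.1}
\frac{LX^2}H\sum_{|h|<H}\ \sum_{j,p\in\Z}\Big|\iint\gamma A(\gamma,x)\,e\big(\gamma X(hF(x)-Ljx-p)\big)\,dx\,d\gamma\Big| .
\end{equation}
The integral with $h=j=p=0$ is $O(1)$. To the others we apply Lemma \ref{A1} with $B=X(|h|+L|j|+|p|)$. If $L|j|+|p|>C|h|$ for a large constant $C$, we may take $Z\asymp B$, and these integrals have sum $O(1)$.

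For the remaining $O(H^3)$ terms we take $Z=X^\eps$. They also have sum $O(1)$, apart from those for which
\begin{equation*}
\frac{Lj}h\in F'(\II),\qquad\Big|F^*\Big(\frac{Lj}h\Big)+\frac ph\Big|\leq\frac{X^{\eps-1}}{|h|}.
\end{equation*}
Here $F^*$ is the Legendre transform, defined by $F^*(F'(x))=xF'(x)-F(x)$, and $|(F^*)''|\asymp1$.

Consider such terms with $H_1/2<|h|\leq H_1$, where $H_1\ll X$. A rational point with least denominator $\asymp Q$ equals $(Lj/h,-p/h)$ for $O(H_1/Q)$ of them. By Lemma \ref{Hux}, summed over dyadic $Q\ll H_1$, their number is
\begin{equation*}
\ll\sum_Q\frac{H_1}Q\,Q^\eps\Big(\frac{X^{\eps-1}Q^3}{H_1}+Q\Big)\ll X^{2\eps}H_1 .
\end{equation*}
Each of these integrals is $O((XH_1)^{-1/2})$. Summing over dyadic $H_1\ll X$, we find that \eqref{A.1} is $O(LX^{2+2\eps}/H)$, which proves the lemma. \qed

\end{document}
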